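# Projective manifolds of codegree four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,L,V)$ be a triplet where $X$ is a smooth complex projective variety and $V\subseteq H^0(X,L)$ embeds $X$. The codegree of the triplet is the degree of its discriminant locus, that is, of the dual variety of $X$. We classify the triplets of codegree four in every dimension. Up to isomorphic projection one finds the subadjoint varieties, three Scorza varieties, one del Pezzo threefold and the quartic scrolls. The proof uses the lines lying on the discriminant and a description of its singular points.

## Introduction

Let $X$ be an irreducible smooth complex projective variety of dimension $n$, and let $L$ be an ample line bundle spanned by $V\subseteq H^0(X,L)$. The singular members of $|V|$ form the *discriminant locus* $\mathcal D(X,V)$. Its degree is the *codegree* $\operatorname{codeg}(X,V)$. In the *classical setting*, where $\phi_V$ is an embedding, $\mathcal D(X,V)$ is the dual variety of $X$.

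In this setting codegree two characterizes quadrics. Zak classified codegree three [Z, IV.5], and the Severi varieties are the main items of his list. Lanteri and Muñoz [LM] carried the classification of codegree at most three over to ample and spanned line bundles on curves and surfaces.

Codegree four is the next case of Zak's problem of classifying manifolds with duals of low degree. It is of special interest because the varieties in the third row of Freudenthal's magic square have quartic duals, see [LaM]. For curves and surfaces the answer is classical, and threefolds of small codegree are studied in [LT] and [FL]. In arbitrary dimension, Ye [Y] recently showed that smooth *Legendrian* varieties of codegree four are subadjoint, leaving the non-Legendrian case open. We solve the problem with no assumption on $X$.

**Theorem.** *Suppose that $\phi_V$ is an embedding. Then $\operatorname{codeg}(X,V)=4$ if and only if $X$, embedded by $|L|$, is one of the following:*

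1. *the twisted cubic, $\mathbb P^1\times Q^{n-1}\subset\mathbb P^{2n+1}$ $(n\ge2)$, $LG(3,6)\subset\mathbb P^{13}$, $G(3,6)\subset\mathbb P^{19}$, $\mathbb S_{15}\subset\mathbb P^{31}$, or $E_7/P_7\subset\mathbb P^{55}$;*
2. *$v_2(\mathbb P^3)\subset\mathbb P^9$, $\mathbb P^3\times\mathbb P^3\subset\mathbb P^{15}$, or $G(2,8)\subset\mathbb P^{27}$;*
3. *the projection of $v_2(\mathbb P^3)$ from one of its points, in $\mathbb P^8$;*
4. *one of the rational normal scrolls $S(1,3)$, $S(1,1,2)$, $S(1,1,1,1)$.*

Here $Q^m$ is a smooth quadric of dimension $m$, $\mathbb S_m$ is the spinor variety of dimension $m$, and $G(a,b)$ parameterizes the $a$-dimensional subspaces of $\mathbb C^b$.

In Section 1 we compare two divisors on the incidence correspondence. One comes from the gradient of the equation of the discriminant, the other from the second fundamental form of $X$.

A quartic hypersurface of large dimension is covered by lines. In Section 2 we carry these lines over to $X$. For $n\geq4$ this leaves only some products and Fano manifolds of index $2n/3$, see (2.1).

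For these Fano manifolds we determine in Section 3 the singular points of the discriminant. Cubic Jordan algebras appear here as local models, see (3.2). In Section 4 we identify the variety of lines through a general point, and hence $X$. Section 5 completes the classification, and the last section contains two remarks.

The self-duality of normal bundles of contact loci is an idea of Ein [Ei]. The idea of testing such a duality by Chern characters on a threefold, used in (3.4), appears in Fedorov's work on the dual defect [Fe].

## 0. Background material

We work over $\mathbb C$. The symbol $\equiv$ denotes numerical equivalence.

**(0.0)** From now on $V$ embeds $X$ in $\mathbb P^N$. We set $c=N-n$, $\mathcal D=\mathcal D(X,V)$, and $\nu(C)=-K_X\cdot C$ for a curve $C$.

For $H\in|V-2x|\cong\mathbb P^{c-1}$, let $II_H$ be the Hessian at $x$ of a local equation of $H$. This quadratic form on $T_xX$ is linear in $H$. It vanishes on the directions of the lines of $X$ through $x$.

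Write $\dim\mathcal D=N-1-k$. The *defect* $k$ is the corank of the general $II_H$, so $k>0$ if $X$ is covered by linear spaces of dimension $>n/2$. Also, $k$ is the least integer with $c_{n-k}(J_1(L))L^k\ne0$, and this number is the codegree, see [T]. In particular, the defect and the codegree do not depend on $V$.

We use adjunction theory as in [BS, Ch. 7, 11], rational curves as in [K], and the following results. Let $Y\subset\mathbb P^M$ be a non-degenerate manifold of dimension $m$, with secant variety $SY$. Put $\delta(Y)=2m+1-\dim SY$. We call $Y$ *prime* if $\mathcal O_Y(1)$ generates $\operatorname{Pic}Y$.

**(0.1)** (Zak [Z].) The singular locus of a hyperplane section of $Y$ has dimension $\le M-m-1$. If $SY\ne\mathbb P^M$, then $M\ge 3m/2+2$, with equality only for the four Severi varieties. In particular, $Y$ is linearly normal if $M<3m/2+1$.

**(0.2)** (Barth–Larsen [La, 3.2].) $H^j(Y,\mathbb Z)=H^j(\mathbb P^M,\mathbb Z)$ for $j\le 2m-M$, and $Y$ is simply connected if $2m-M\geq 1$. After projecting, the same holds with $\delta(Y)-1$ in place of $2m-M$.

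**(0.3)** Let $Y$ be a prime Fano manifold of index $i>(m+1)/2$. The lines through a general point form a smooth variety $\mathcal L(Y)\subset\mathbb P^{m-1}$ of dimension $i-2$. It is irreducible if $i\ge(m+3)/2$.

(a) $Y$ is conic-connected if $i>2m/3$, or if $i\ge(m+3)/2$ and $S\mathcal L(Y)=\mathbb P^{m-1}$ ([HK], [IR1, Prop. 2.5]).

(b) If $\mathcal L(Y)$ is projectively equivalent to the variety of lines through a point of an irreducible Hermitian symmetric space, then $Y$ is that space [Mo].

(c) If $\operatorname{ch}_2(T_Y)=\alpha\, c_1(\mathcal O_Y(1))^2$, then $-K_{\mathcal L(Y)}\equiv\big(\alpha+\frac12\dim\mathcal L(Y)\big)\mathcal O(1)$ [AC, Prop. 1.3].

**(0.4)** (a) If $Y$ is conic-connected by conics $C$, then $-K_Y\cdot C\le m+\delta(Y)$. Equality holds exactly when $Y$ is an *LQEL-manifold*, that is, two general points lie on a quadric of dimension $\delta(Y)$ in $Y$ [IR2, Prop. 3.2].

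(b) Let $Y$ be an LQEL-manifold with $\delta=\delta(Y)\ge3$. Then $Y$ is prime of index $(m+\delta)/2$, and $H\mapsto II_H$ is injective at a general point. Moreover $\mathcal L(Y)\subset\mathbb P^{m-1}$ is a linearly normal LQEL-manifold with secant defect $\delta-2$ [R, Prop. 1.3, Thm. 2.3].

(c) A linearly normal conic-connected manifold which is not prime is one of the following [IR1, Thm. 2.2]: $v_2(\mathbb P^m)$; its projection from the span of some $v_2(\mathbb P^s)$; a Segre variety $\mathbb P^a\times\mathbb P^b$; a hyperplane section of a Segre variety with $a,b\geq2$. The Segre varieties have $\delta=2$ and the others have $\delta=1$.

**(0.5)** Let $F$ be a cubic form with non-zero Hessian determinant. Suppose $F^2=G(\nabla F)$ for some cubic form $G$. Then $F$ is the norm of a semisimple Jordan algebra $J$ of rank three ([EKP, Thm. 3.10], [CS]).

Let $J$ be simple, of dimension $3r$, so that $r\in\{2,3,5,9\}$. We use the following standard facts, see [Z, Ch. IV]. Hats denote affine tangent spaces.

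- The partials of $F$ generate the ideal of a Severi variety $\mathcal S\subset\mathbb P(J)$. It has dimension $2r-2$, is an LQEL-manifold with $\delta=r-1$, and is dual to $\{G=0\}$.
- For $v\in\mathcal S$, both $\operatorname{Hess}F(v)$ and the map $u\mapsto \operatorname{Hess}F(u)|_{\hat T_v\mathcal S}$ have kernel $\hat T_v\mathcal S$ and rank $r+1$.
- The singular locus $\mathcal S^*$ of $\{G=0\}$ is isomorphic to $\mathcal S$. A smooth point $e$ of $\{G=0\}$ is a hyperplane tangent to $\mathcal S$ only at $\nabla G(e)$. A point $e\in\mathcal S^*$ is tangent along a quadric of dimension $r-1$ spanning $(\hat T_e\mathcal S^*)^\perp$.

## 1. Two divisors on the incidence correspondence

In Sections 1–4 we assume that $\mathcal D=\{f=0\}$ is a quartic hypersurface. Then $c\ge2$, because a smooth hypersurface of degree $d$ has codegree $d(d-1)^n\neq4$.

Let $\mathcal Y=\{(x,H):H\in|V-2x|\}$, with projections $p:\mathcal Y\to X$ and $q:\mathcal Y\to\mathcal D$. Put $h=p^*L$ and $\xi=q^*\mathcal O(1)$. The map $p$ is a $\mathbb P^{c-1}$-bundle, and $K_{\mathcal Y}=2K_X+(n+1)h-c\xi$.

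By biduality, $q$ is birational and $\mathcal Y$ is the conormal variety of $\mathcal D$. Hence $df=\lambda\cdot x$ on $\mathcal Y$, for a section $\lambda$ of $3\xi-h$. Let $\Delta$ be the divisor of $\lambda$; its support is $q^{-1}(\operatorname{Sing}\mathcal D)$. Let $R$ be the divisor of $\det II$. Then

$$\Delta\sim3\xi-h,\qquad R\sim2K_X+n(h+\xi),$$
$$K_{\mathcal Y}=(3-N)\xi+R-\Delta,\qquad 2K_X+\tfrac{4n}3h\equiv R-\tfrac n3\Delta. \tag{1.1}$$

Let $\Gamma\subset\mathcal Y$ be the preimage of a general plane of $|V|$. It is the normalization of a plane quartic. Adjunction gives $(\Delta-R)\Gamma=6-2g(\Gamma)\ge0$, and $g(\Gamma)=3$ exactly when $\mathcal D$ is normal. So we get the following.

**(1.2)** If $n\ge3$, then $(3K_X+2nh)\Gamma\le0$, and equality implies that $\mathcal D$ is normal. Since $p(\Gamma)$ joins two general points of $X$, a semiample divisor $A$ on $X$ with $A\cdot\Gamma\le0$ is numerically trivial.

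**(1.3) Local coordinates.** Fix $\zeta=(x,H)\in\mathcal Y$. Choose analytic coordinates $(w_0,w)$ on $|V|$, centered at $H$, such that $x$ is the covector $dw_0$. Near $\zeta$ we have $\lambda=f_{w_0}$. The functions $\eta=f_w/\lambda$ are regular on $\mathcal Y$, vanish at $\zeta$, and satisfy $dw_0+\eta\,dw=0$.

The space $T_\zeta\mathcal Y$ is Lagrangian in the $(w,\eta)$-space. So after a linear change we can split $w=(w',w'')$ and $\eta=(\eta',\eta'')$ in such a way that $(w',\eta'')$ are coordinates on $\mathcal Y$ and $dw''=0$ on $T_\zeta\mathcal Y$.

Modulo the tangent spaces to the fibres of $p$, the differential $dq$ induces $II$. Hence the number $\kappa$ of variables $\eta''$ is the corank of $II_H$. The symmetric $\kappa\times\kappa$ matrix
$$\Psi=\partial w''/\partial\eta''$$
vanishes at $\zeta$, and $\det\Psi$ defines $R$.

Let $P$ be the Hessian of $f$ restricted to the vectors $\partial_{w''_i}-\eta''_i\partial_{w_0}$. Differentiating $f_{w''}=\lambda\eta''$ and $f_{w_0}=\lambda$ with respect to $\eta''$ gives
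$$P\Psi=\lambda I. \tag{1.3.1}$$
In particular $\operatorname{Supp}R\subseteq\operatorname{Supp}\Delta$.

We call $H$ a *node of rank $s$* if $s\geq2$ and $f=u_1^2+\dots+u_s^2$ in suitable analytic coordinates at $H$.

**(1.4) Lemma.** *Suppose that the divisor $\Delta$ is smooth at $\zeta=(x,H)$, and let $r\ge0$ be the multiplicity in $R$ of the component through $\zeta$. Then $H$ is a node of rank $r+2$, and $Q=q^{-1}(H)$ is a smooth quadric of dimension $r$. If $r\geq1$, then along $Q$ we have*
$$\ker II_H=T_Q,\qquad N_{Q/X}\cong N_{Q/X}^*(1),\qquad -2K_X|_Q\equiv(n+r)L|_Q .$$

*Proof.* Restrict (1.3.1) to an arc on which $\lambda$ has order one. Then $P(\zeta)$ is invertible and $\det\Psi$ has order $\kappa$. So $\kappa=r$.

Differentiating $f_w=\lambda\eta$ at $\zeta$ gives $f_{ww'}(H)=0$. On the other hand $d\lambda\ne0$ gives $f_{w_0w'}(H)\ne0$. So the Hessian of $f$ at $H$ has rank $r+2$.

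The map $q|_\Delta$ has rank at least $N-2-r$ at $\zeta$. Hence $\operatorname{Sing}\mathcal D$ has codimension at most $r+2$ in $|V|$ at $H$. By the splitting lemma, $H$ is a node of rank $r+2$.

Thus $Q$ is the quadric dual to the tangent cone, and $\Delta$ is smooth along $Q$. The corank of $II_H$ is then $r$ at every point of $Q$. So $II_H$ has kernel $T_Q$ and is non-degenerate on $N_{Q/X}$. Taking determinants gives the last formula. ∎

Every prime divisor on $\mathcal Y$ has class $a\xi-p^*D$, and we call $a$ its *degree*. It dominates $X$ exactly when $a>0$. Counted with multiplicities, the components of $\Delta$ have total degree $3$, and those of $R$ have total degree $n$.

**(1.5) Remark.** Suppose that the components of $\Delta$ of positive degree are reduced, and let $x$ be general. A general pencil in $|V-2x|$ meets $\Delta$ at three points, to which (1.4) applies. Kernels of distinct members of a regular pencil of quadrics are independent. So the tangent spaces of the three quadrics split $T_xX$ as a direct sum.

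## 2. Lines on the discriminant

**(2.1) Proposition.** *If $n\ge4$, then $X$ is $\mathbb P^1\times Q^{n-1}$, or $\mathbb P^3\times\mathbb P^3$, or a prime Fano manifold of index $2n/3$.*

The proof takes up the rest of this section.

**(2.2) A rational curve of large anticanonical degree.** The lines of $\mathcal D$ through a general point are cut out by four equations in $\mathbb P^{N-1}$. So they form a family of dimension $\ge N-5\geq1$.

Let $\mu\subset\mathcal Y$ be the strict transform of a general line in a component of this family. It is a free curve, so $-K_{\mathcal Y}\cdot\mu-2\ge N-5$. Put $\beta=p_*\mu$ and $e=L\cdot\beta$. From (1.1) we get
$$0\le R\mu\le\Delta\mu=3-e,\qquad 2\nu(\beta)=n(e+1)-R\mu .$$
If $e=0$, then $n=R\mu\le3$, which is excluded. So $\beta$ is the class of a free morphism $\mathbb P^1\to X$, and one of the following holds:
$$e=1,\ \nu(\beta)\ge n-1;\qquad e=2,\ \nu(\beta)\ge\tfrac{3n-1}2;\qquad e=3,\ \nu(\beta)=2n .$$

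**(2.3) Lemma.** *$X$ contains a free line $\ell$ with $\nu(\ell)\ge(n+2)/2$.*

*Proof.* This is clear if our morphism has a line as its image, because $2n/3>(n+1)/2$. Otherwise it is birational onto its image, $e\in\{2,3\}$, and $\nu(\beta)\ge n+2$.

Let $M$ be the corresponding component of the space of stable maps with two marked points. Its dimension is $\nu(\beta)+n-1>2n$. By bend and break, the general fibre of the evaluation $M\to X\times X$ meets the divisor of maps whose marked points are separated by a node. So this divisor has a component $B$, of dimension $\nu(\beta)+n-2$, whose general member sends each marked point to a general point of $X$. On each side of the node there is then a free component.

If $e=2$, we get two free lines and we are done. The same argument applies to any free conic with $\nu\ge n+2$.

Let $e=3$. If the two free components have degrees $1$ and $2$, then either the line has $\nu\ge n-1$ or the other component has $\nu\ge n+2$. In both cases we are done. We are also done if there are three free lines.

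There remains the case of two free lines $\ell_1,\ell_3$ through the marked points and a non-free line $\ell_2$. Let $E\subsetneq X$ be the union of the non-free lines. It meets $\ell_1\cup\ell_3$ in a finite set. We count parameters.

- If $\ell_2$ is the middle component, it is determined up to finitely many choices by the two pointed lines. These depend on $2n-4+\nu(\ell_1)+\nu(\ell_3)$ parameters.
- Otherwise $\ell_1$ and $\ell_3$ are attached to each other, and the pointed pair depends on $n-2+\nu(\ell_1)+\nu(\ell_3)$ parameters. The line $\ell_2\subseteq E$ passes through one of finitely many points, and adds at most $n-2$ parameters.

In both cases $3n-2=\dim B\le 2n-4+\nu(\ell_1)+\nu(\ell_3)$. The assertion follows. ∎

**(2.4) The extremal ray.** Fix such a line $\ell$ and put $\sigma=\nu(\ell)$. Let $\ell'\not\equiv\ell$ be another line, and take $z\in\ell'$.

The deformations of $\ell$ through $z$ sweep out a cone of dimension $\ge\sigma-1$. Those of $\ell'$ sweep out a cone of dimension $\ge\nu(\ell')-1$, and of dimension $\ge\nu(\ell')$ if the family of $\ell'$ is not covering. The two cones have no common line, so they meet only at $z$. Hence $\sigma+\nu(\ell')\le n+2$.

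If equality holds, both families are covering. By [O], two numerically independent unsplit covering families with these degrees make $X$ a product of two projective spaces. This product is Segre embedded, and it has defect zero and codegree four only for $\mathbb P^3\times\mathbb P^3$. So we may assume
$$\nu(\ell')\le n+1-\sigma<\sigma\quad\text{for every line }\ell'\not\equiv\ell. \tag{2.4.1}$$

Put $A=K_X+\sigma L$. An extremal ray on which $A\le0$ is spanned by a rational curve with $\nu\le n+1$, hence by a line. By (2.4.1) it is the ray of $\ell$. So $A$ is nef and supports the contraction $\varphi:X\to Y$ of this ray, which is of fibre type.

**(2.5) The case $\sigma\ge n-1$.** Linear spaces, quadrics and manifolds of positive defect are excluded. By adjunction theory, three possibilities remain.

(a) *$X$ is a del Pezzo manifold.* As $c\geq2$, it is an intersection of two quadrics, a linear section of $G(2,5)$, or $\mathbb P^2\times\mathbb P^2$. The codegrees are $4(n+1)$, $5$ and $3$. So this case does not occur.

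(b) *$\varphi$ is a quadric fibration over a curve of genus $g$.* Then $X\subset\mathbb P(\mathcal E)$, where $\mathcal E=\varphi_*L$ is spanned, of rank $n+1$ and degree $\epsilon$. The class of $X$ is $2L-bF$, with $F$ a fibre. The discriminant of the fibration has degree $2\epsilon-(n+1)b\ge0$. Moreover
$$c(J_1(L))=\frac{(1+\epsilon F)(1+L+(2g-2)F)}{1-L+bF},\qquad L^n=2\epsilon-b,\qquad L^{n-1}F=2 .$$
Thus $4=c_n(J_1(L))=4(2\epsilon-nb+g-1)$. It follows that $b\le2-g$ and $\deg X=2-g+(n-1)b$. Since $\deg X\geq3$, we have $b\ge1$, and so $g\le1$.

If $g=1$, then $\deg X=n$, while (0.2) gives $c\ge n$. This is impossible, so $g=0$.

A trivial quotient of $\mathcal E$ would give a curve of $L$-degree zero meeting $X$ negatively, hence contained in $X$. So $\mathcal E$ is ample and $\epsilon\ge n+1$. As $2\epsilon=nb+2$ and $b\le 2$, we get $b=2$ and $\mathcal E=\mathcal O(1)^{n+1}$. Therefore $X=\mathbb P^1\times Q^{n-1}$.

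(c) *$X=\mathbb P(\mathcal E)$ is a scroll over a smooth surface $Y$.* The defect is zero, so $n=4$. From $c(J_1(L))=c(\mathcal E)\,c(\Omega_Y\otimes L)$ we get $c_2(\mathcal E)=4$ and $\varphi_*p_*\Gamma=c_1$, where $c_1=c_1(\mathcal E)$. Also $A=\varphi^*A_Y$, with $A_Y=K_Y+c_1$ ample.

By (1.1), $2A\sim R+2\xi-2\Delta$. Hence the even number $A_Y\cdot c_1=A\cdot\Gamma$ is at most $4$. On the other hand $c_1^2=\deg X+4\ge9$, because a fourfold of degree at most $4$ is a complete intersection or a scroll over a curve. The Hodge index theorem gives $A_Y^2=1$ and $A_Y\cdot c_1=4$.

So $(Y,A_Y)$ has degree one and sectional genus zero, that is, $Y=\mathbb P^2$ and $c_1=4$. Then $\mathcal E$ is uniform of type $(2,1,1)$. By [El] it is $\mathcal O(2)\oplus\mathcal O(1)^2$ or $T_{\mathbb P^2}\oplus\mathcal O(1)$. These have $c_2=5$ and $c_2=6$, a contradiction.

**(2.6) The case $\sigma\le n-2$.** Here $n\ge6$ and $e\in\{2,3\}$.

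By bend and break, $\beta$ is a sum of classes of rational curves with $\nu\le n+1$. If $e=3$, a line and such a conic have total $\nu<2n$. So $\beta$ is a sum of $e$ lines. If one of them is not equivalent to $\ell$, then (2.4.1) gives $\nu(\beta)\le n+1+(e-2)\sigma$, contrary to (2.2). Therefore $\beta\equiv e\ell$.

If $e=3$, then $\sigma=2n/3$, and $A\equiv0$ by (1.2). So $X$ is a prime Fano manifold of index $2n/3$, as required.

It remains to exclude $e=2$. In this case $\Delta\mu=1$. A component of $\Delta$ of class $a\xi-p^*D$ meets $\mu$ in $a-2D\cdot\ell$ points. So exactly one component $\mathcal F_0\equiv a_0\xi-p^*D_0$ has odd degree. It is reduced in $\Delta$, and its multiplicity in $R$ is $r_0=R\mu\le1$.

If $a_0=3$, then $n=3r_0\le3$. So $a_0=1$ and $D_0\cdot\ell=0$. There is exactly one more component $\mathcal F_1$ of positive degree. It is reduced, has degree $2$, and has multiplicity $r_1=(n-r_0)/2\ge3$ in $R$.

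By (1.4), the lines in the quadrics given by $\mathcal F_1$ have
$$\nu=(n+r_1)/2=(3n-r_0)/4=\sigma .$$
Hence $\varphi$ contracts these quadrics, and (1.5) gives $\dim Y\le r_0$.

Suppose $r_0=1$. Then $\mathcal F_0$ gives conics $C$ through a general point, with $\nu(C)=n+1$ and $D_0\cdot C=-\Delta\cdot C=2$. So $C$ is not proportional to $\ell$, and $Y$ is a curve.

The deformations of $C$ through that point cannot form an unsplit family, since otherwise $X$ would have Picard number one. Thus $C\equiv\ell'+\ell''$ with $\ell'\not\equiv\ell$. The cone of deformations of $\ell'$ through a point is finite over $Y$, so $\nu(\ell')\le2$. Then $n+1\le2+\sigma\le n$, which is absurd.

Suppose $r_0=0$. Then $X$ has Picard number one and $\mathcal F_0\equiv\xi$. There is no component of degree zero, because it would be numerically trivial. So $R=r_1\mathcal F_1$, and $q(R)$ has codimension $r_1+2\ge5$ in $|V|$.

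The preimage in $\mathcal Y$ of a general $\mathbb P^3\subset|V|$ is therefore a smooth irreducible surface, unramified over $\mathbb P^3$. By the Fulton–Hansen theorem [La, 3.4] it is embedded. But it meets $\mathcal F_0$, so its image is singular. This contradiction completes the proof of (2.1). ∎

## 3. Singular points of the discriminant

**(3.0)** Let $X$ be a prime Fano manifold of dimension $n=3r$ and index $2r$, with $r\ge3$, whose discriminant is a quartic hypersurface. These assumptions do not depend on $V$.

By (1.2), $\mathcal D$ is normal, so the components of $\Delta$ are $q$-exceptional. The group $\operatorname{Pic}\mathcal Y$ has rank two and $3\xi-h$ is primitive. Hence $\Delta$ is a prime divisor and $R=r\Delta$.

By (1.4), the general point of $\Sigma=\operatorname{Sing}\mathcal D$ is a node. Every node has rank $r+2$, and $II$ has corank $r$ over it.

The variety $\mathcal L=\mathcal L(X)\subset\mathbb P^{3r-1}$ is smooth and irreducible, of dimension $2r-2$. By (1.5) it contains three quadrics $Q^{r-2}$ which together span $\mathbb P^{3r-1}$. So it is non-degenerate. By (0.4)(a), we have:

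**(3.0.1)** If $\mathcal L$ is conic-connected by conics of anticanonical degree $\ge3r-3$, then $S\mathcal L\ne\mathbb P^{n-1}$.

**(3.1) Lemma.** *No hyperplane section of $\mathcal D$ has a point of multiplicity four.*

*Proof.* Suppose that $\mathcal D\cap\{l=0\}$ is a cone with vertex $H$. The divisor of $l$ on $\mathcal Y$ has a component of degree one, and this is different from $\Delta$. So a general $x\in X$ is the tangent hyperplane to $\mathcal D$ at a smooth point $H'$ of $\mathcal D$ with $l(H')=0$. The line $HH'$ lies in $\mathcal D$, so $x\in H$. Then $X\subset H$, which is absurd. ∎

**(3.2) Proposition.** *Let $H\in\Sigma$ be a point which is not a node, and put $Z=q^{-1}(H)$. Then one of the following holds.*

(a) *$H$ is a triple point and $\dim Z\ge2r$.*

(b) *$H$ is a double point, and its tangent cone is twice a hyperplane $x_0\in X$. Then $II_H=0$ at $x_0$, and $T_{x_0}X$ is a simple Jordan algebra $J$ of rank three. Moreover $Z$ contains the cone with vertex $x_0$ over the Severi variety $\mathcal S\subset\mathbb P(J)$, so $\dim Z\ge2r-1$.*

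*Proof.* Let $C$ be the initial form of $f$ at $H$, of degree $m$. By (3.1), $m\le3$, and $C$ has no linear factor if $m=3$.

Suppose first that $C$ is reduced. Take a general point $y$ of $\{C=0\}$ and an arc $H+ty+\cdots$ in $\mathcal D$. It lifts to an arc through $\zeta=(dC(y),H)$ on which $\lambda$ has order $m-1$. If $m=2$, then $\Delta$ is smooth at $\zeta$ and $H$ is a node. So $m=3$.

Use linear coordinates in (1.3). Along the arc, $P=tP_1+\cdots$ and $\Psi=t\Psi_1+\cdots$. By (1.3.1), $P_1$ and $\Psi_1$ are invertible. Hence $\kappa$ is the order of $\det\Psi$, which is $2r$.

Now $P_1$ is the restriction of $\operatorname{Hess}C(y)$ to a subspace of the tangent hyperplane of $\{C=0\}$ at $y$. So the dual variety of $\{C=0\}$ has dimension at least $2r$. It is contained in $Z$, and this gives (a).

If $C$ is not reduced, then $m=2$. In suitable analytic coordinates,
$$f=w_0^2+g(w),\qquad g=g_3+\cdots .$$
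The cubic term $g_3$ is non-zero, by (3.1) applied to the hyperplane $x_0=dw_0$.

Consider the arcs in $\mathcal D$ with $w=t^2y$ and $g_3(y)\ne0$. On them $\eta=\nabla g/2w_0=O(t)$. So they lift to arcs through $\zeta=(x_0,H)$, and $\zeta\in\mathcal Y$.

Take coordinates as in (1.3) at $\zeta$, so that $\lambda=2w_0$. The involution $w_0\mapsto-w_0$ acts on $\mathcal Y$ by $(w',\eta'')\mapsto(w',-\eta'')$. Thus $w''$ is even in $\eta''$ and $w_0$ is odd. After replacing $w''$ by $w''-w''(w',0)$, we may assume that $w''$ vanishes on $\{\eta''=0\}$.

Give $\eta''$ weight one and $w'$ weight two. The matrix $\Psi$ is symmetric, and $\partial w_0/\partial\eta''=-\Psi\eta''$. So there is a cubic form $F$ such that
$$w''=\nabla F(\eta'')+(\text{weight}\ge4),\qquad w_0=-2F(\eta'')+(\text{weight}\ge5). \tag{3.2.1}$$

The arcs above have arbitrary general $y$, so $\nabla F$ is dominant. Also $\kappa>0$, because $w_0\not\equiv0$. We now take initial forms in the relations $\det\Psi=(\text{unit})\,w_0^r$ and $w_0^2=-g$. This gives
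$$\det\operatorname{Hess}F=\text{const}\cdot F^r\neq0,\qquad 4F^2=-g_3(w',\nabla F).$$
The first identity gives $\kappa=3r=n$. So $II_H=0$ at $x_0$, and $dp$ identifies the $\eta''$-space $J$ with $T_{x_0}X$. The second identity shows that $g_3$ depends only on $w''$, and that (0.5) applies.

A non-simple algebra has a norm $y\,\theta$, with $y$ linear and $\theta$ quadratic. Its Hessian determinant is a multiple of $y^{n-2}\theta$, which is not a power of the norm. So $J$ is simple.

Finally, take arcs with $w=ty+t^2y_2$, where $y$ is a smooth point of $\{g_3=0\}$. On them $w_0=at^2+\cdots$, and $a\ne0$ can be prescribed by the choice of $y_2$. The limit tangent hyperplane is $2a\,dw_0+dg_3(y)$. These points of $Z$ fill out the cone over $\mathcal S$. ∎

**(3.3) Proposition.** *Suppose that $c\le2r$ and that some point of $\Sigma$ is not a node. Then $S\mathcal L\ne\mathbb P^{n-1}$.*

*Proof.* By (0.1) and (3.2), there are no triple points and $c=2r$. We will show that the lines through a point $x_0$ as in (3.2)(b) are free outside codimension two in $\mathcal S$, and then deform a conic.

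*Step 1: the non-nodal locus.* Let $S\subset\Sigma$ be the set of points which are not nodes. It is closed, and $\operatorname{Hess}f$ has rank one on it. The image of the Hessian defines a morphism $\gamma:S\to X$, $H\mapsto x_0$. It satisfies $\gamma^*L\equiv\xi$, so it is finite.

In the coordinates of (3.2.1), the section $H\mapsto(\gamma(H),H)$ has image $\{\eta''=0\}$. Indeed, it satisfies $\eta=0$. Conversely, $II$ vanishes on $\{\eta''=0\}$, so these points lie over $S$. Hence $S=\{w_0=w''=0\}$ is smooth of dimension $c-1=2r-1$.

The embedded tangent space of $S$ at $H$ is $|V-2\gamma(H)|$. So $\hat TS=\gamma^*N^*_{X/\mathbb P^N}(1)$, which has first Chern class $-(r+1)\xi$.

Choose $H$ general in a component of $S$. Then $\gamma$ is an immersion at $H$, and the lines of $S$ through $H$ are free.

The fibre $p^{-1}(x_0)$ is a graph $\eta''=\psi(w')+\cdots$, with $\psi$ linear. Then $d\gamma=-\psi$, so $\Phi=\operatorname{Im}\psi\subset J$ has dimension $2r-1$. Identify the $w'$-space with an affine chart of $|V-2x_0|$ centered at $H$. Along the fibre, $II$ is represented by $\Psi$, and it is linear in $w'$. Hence, up to a non-zero constant,
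$$II_{H+w'}=\operatorname{Hess}F(\psi(w')). \tag{3.3.1}$$

Call $v\in\mathcal S$ *good* if $\Phi+\hat T_v\mathcal S=J$. At a good point, the quadrics (3.3.1) cut out a scheme with tangent space of dimension $2r-2$. So the corresponding line $\ell\subset X$ has $h^0(N_\ell(-1))\le2r-2=\chi(N_\ell(-1))$. Therefore $\ell$ is free.

*Step 2: every $v\in\mathbb P(\Phi)\cap\mathcal S$ is good.* Write $v=\psi(w')$ and $H_t=H+tw'$. For $t\neq0$, the form $II_{H_t}$ has corank $2r-1>r$ at $x_0$. So the line $\mu=\{H_t\}$ lies in $S$. Since it is free,
$$\hat TS|_\mu=\mathcal O^{r-1}\oplus\mathcal O(-1)^{r+1}.$$

We claim that every $u$ with $\psi(u)\in\hat T_v\mathcal S$ is tangent to $S$ along $\mu$. Such vectors $u$, together with $H$, then give constant sections of $\hat TS|_\mu$. Hence $\dim(\Phi\cap\hat T_v\mathcal S)\le r-2$, which means that $v$ is good.

To prove the claim, let $\mathcal G=q^{-1}(S)$. Near $\zeta$ it is defined by $w''=0$. By (3.2.1), its tangent cone lies in the integral scheme $\{\nabla F(\eta'')=0\}$, of codimension $r+1$. But $\mathcal G$ contains the union of the cones given by (3.2)(b), which also has codimension $r+1$. So $\mathcal G$ equals this union near $\zeta$, and $II$ has rank at most $r+1$ on it.

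At $\zeta_t=(x_0,H_t)$, with $t\neq0$ small, the rank of $II$ is exactly $r+1$. Differentiate $II$ and restrict the derivative to $\ker II$. This gives a linear map
$$T_{\zeta_t}\mathcal Y\longrightarrow S^2(\ker II)^*,$$
which vanishes on $T_{\zeta_t}\mathcal G$.

As $t\to0$, this map tends to $(w',\eta'')\mapsto\operatorname{Hess}F(\eta'')|_{\hat T_v\mathcal S}$, which has rank $r+1$ by (0.5). So for small $t$ its kernel is exactly $T_{\zeta_t}\mathcal G$. By (3.3.1) and (0.5), the kernel contains $u$. Applying $dq$, we get $u\in T_{H_t}S$, and the claim follows.

*Step 3: the points which are not good have codimension at least two in $\mathcal S$.* They are the points of tangency of the hyperplanes $e\in\mathbb P(\Phi^\perp)\cong\mathbb P^r$.

For $e\in\mathbb P(\Phi^\perp)\cap\mathcal S^*$, a dimension count gives
$$\dim\big(\Phi\cap(\hat T_e\mathcal S^*)^\perp\big)=\dim\big(\Phi^\perp\cap\hat T_e\mathcal S^*\big).$$
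If this number were at least $2$, then $\mathbb P(\Phi)$ would meet the contact quadric of $e$, contrary to Step 2. So $\mathbb P(\Phi^\perp)\cap\mathcal S^*$ is finite. It contributes a set of dimension at most $r-1$.

Suppose that $g_3$ vanishes on $\Phi^\perp$. For general $e\in\Phi^\perp$, the point $\nabla g_3(e)$ then lies in $\mathbb P(\Phi)\cap\mathcal S$ and is not good. This again contradicts Step 2. So the remaining hyperplanes $e$ also contribute a set of dimension at most $r-1$. As $r-1\le2r-4$, Step 3 is proved.

*Conclusion.* The variety $\mathcal S$ is homogeneous. So a general conic $C\subset\mathcal S$ through two general points consists of good points. The bundle $T_{\mathcal S}|_C$ is ample of degree $3r-3$.

By Step 1, the space of pointed lines of $X$ is smooth over $X$ along $C$, with fibre $\mathcal S$. Since $H^1(T_{\mathcal S}|_C)=0$, the conic deforms into the general fibre $\mathcal L$. There $T_{\mathcal L}$ remains ample on it, of the same degree. Now apply (3.0.1). ∎

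**(3.4) Lemma.** *If $b_4(X)=b_6(X)=1$, then $S\mathcal L\ne\mathbb P^{n-1}$.*

*Proof.* Write $\operatorname{ch}_2(T_X)=\alpha L^2$ and $\operatorname{ch}_3(T_X)=\alpha'L^3$.

A general $\mathbb P^4\subset|V|$ misses $\Sigma$. On its preimage in $\mathcal Y$ we have $h=3\xi$, and $II$ makes $p^*T_X(-2\xi)$ self-dual. So the third Chern character of this bundle vanishes:
$$27\alpha'-18\alpha+8r=0 .$$

Let $Q$ be a quadric as in (1.4). Then $\operatorname{ch}(T_Q)=(r+2)e^L-1-e^{2L}$. The self-duality of $N_{Q/X}$ kills the term of degree three in $\operatorname{ch}(N_{Q/X})\,e^{-L/2}$. This reads
$$\alpha'-\tfrac\alpha2+\tfrac r6+\tfrac12=0 .$$

Hence $\alpha=7r/9-3$. By (0.3)(c), $-K_{\mathcal L}\equiv i\,\mathcal O(1)$ with $i=16r/9-4$. Since $\mathcal L$ contains conics, $9$ divides $r$.

Then $\mathcal L$ is prime by (0.2), and $i>\frac23\dim\mathcal L$. So $\mathcal L$ is conic-connected by (0.3)(a). Since $2i\ge3r-3$, we conclude by (3.0.1). ∎

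## 4. Fano manifolds of index $2n/3$

**(4.1) Proposition.** *Let $X$ be as in (3.0), with $S\mathcal L=\mathbb P^{n-1}$. Then $X$ is an LQEL-manifold and $\delta(X)=r\le6$.*

*Proof.* Put $\delta=\delta(X)$. By (0.3)(a), $X$ is conic-connected, so $\delta\ge r$ by (0.4)(a). By (3.4) and (0.2), $\delta\le6$. In view of (0.4)(a), it is enough to exclude $\delta>r$.

Suppose $\delta>r$, so that $r\le5$. After an isomorphic projection we may assume $N=2n+1-\delta$. Then $3r-5\le c\le2r$.

By (3.3), all points of $\Sigma$ are nodes. So $\Sigma$ is smooth of codimension $r+2$ in $|V|$. The map $q$ is the blow-up of $\mathcal D$ along $\Sigma$, and $\Delta\to\Sigma$ is a smooth fibration with fibre $Q^r$.

Assume first that $(r,c)\ne(3,4)$. Then $2\dim\Sigma-N=r+c-4\ge4$. By (0.2), $\Sigma$ is simply connected and has the cohomology of $\mathbb P^N$ up to degree four.

By the Lefschetz theorem, $\mathcal D$ has the cohomology of $\mathbb P^N$ up to degree seven. So the exact sequence of the blow-up gives
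$$b_j(\mathcal Y)=1+b_j(\Delta)-b_j(\Sigma),\qquad j=4,6 .$$
Compute the left side from the bundle $\mathcal Y\to X$, and $b_j(\Delta)$ from the fibration $\Delta\to\Sigma$. We obtain
$$b_4(X)=b_4(Q^r),\qquad b_6(X)=b_6(Q^r).$$
For $r=3$ or $5$ this contradicts (3.4). For $r=4$ it gives $b_4(X)=2$, which contradicts (0.2) because $\delta\ge5$.

Now let $(r,c)=(3,4)$, so that $N=13$ and $\dim\Sigma=8$. The Hessian of $f$ is a non-degenerate $\mathcal O(4)$-valued form on the normal bundle of $\Sigma$. Hence $K_\Sigma=\mathcal O_\Sigma(-4)$. By Kodaira vanishing and Serre duality,
$$\sum_{j\ge0}\chi(\mathcal O_\Sigma(j))\,t^j=\frac{u(t)}{(1-t)^9},$$
where $u=\sum u_it^i$ is a palindromic polynomial of degree five.

We have $Rq_*\mathcal O(-\Delta)=\mathcal I_{\Sigma/\mathcal D}$, and therefore
$$\chi(\mathcal I_{\Sigma/\mathcal D}(j))=\chi(\mathcal Y,h+(j-3)\xi).$$
The fibres of $p$ are $\mathbb P^3$'s. So this number is $0$ for $j=0,1,2$, and it is $h^0(L)$ for $j=3$. It follows that
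$$u(t)\equiv(1-t)^{-5}-h^0(L)\,t^3\pmod{t^4}.$$
The equality $u_2=u_3$ now reads $15=35-h^0(L)$, so $h^0(L)=20$. But a ninefold in $\mathbb P^{13}$ is linearly normal by (0.1). This is a contradiction. ∎

**(4.2) Proposition.** *Let $X$ be a prime Fano manifold of dimension $n\ge4$ and index $2n/3$, whose discriminant is a quartic hypersurface. Then $X$ is $LG(3,6)$, $G(3,6)$, $G(2,8)$, $\mathbb S_{15}$ or $E_7/P_7$.*

*Proof.* Write $n=3r$.

If $r=2$, we use Mukai's classification [Mu]. As $c\geq2$, the possibilities and the values of $c_6(J_1(L))$ are as follows.

| $X$ | $c_6(J_1(L))$ |
|---|---|
| complete intersection of type $(2,3)$ | $762$ |
| complete intersection of type $(2,2,2)$ | $224$ |
| quadric section of the cone over $G(2,5)$ | $84$ |
| linear section of $\mathbb S_{10}$ | $12$ |
| linear section of $G(2,6)$ | $12$ |
| $LG(3,6)$ | $4$ |

So $X=LG(3,6)$.

Let $r\ge3$, and suppose first that $S\mathcal L\ne\mathbb P^{n-1}$. Since $n-1=\frac32\dim\mathcal L+2$, the variety $\mathcal L$ is a Severi variety by (0.1). By (0.3)(b), $X$ is $G(3,6)$, $\mathbb S_{15}$ or $E_7/P_7$.

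Suppose now that $S\mathcal L=\mathbb P^{n-1}$. By (4.1) and (0.4)(b), $r\le6$, and $\mathcal L\subset\mathbb P^{3r-1}$ is a linearly normal LQEL-manifold with $\delta(\mathcal L)=r-2$. Its conics have anticanonical degree $3r-4$.

*Case $r=3$.* The degree $3r-4$ is odd, so $\mathcal L$ is not prime. By (0.4)(c), it is the scroll $S(1,1,1,2)\subset\mathbb P^8$. Its ideal is generated by the minors of a $2\times5$ matrix. A quadric containing it thus comes from a skew $5\times5$ matrix, and has rank at most $8$. This is impossible, because the general $II_H$ is non-degenerate and vanishes on $\mathcal L$.

*Case $r=5$.* By (0.4)(b), $\mathcal L$ would have index $11/2$, which is absurd.

*Case $r=6$.* By (0.4)(b), $\mathcal L(\mathcal L)\subset\mathbb P^9$ is a linearly normal fivefold with $\delta=2$. Its conics have anticanonical degree $7$. By (0.4)(c) it is $\mathbb P^1\times\mathbb P^4$. Then $\mathcal L\cong G(2,7)$ by (0.3)(b). But $G(2,7)$ is not linearly normal in $\mathbb P^{17}$.

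*Case $r=4$.* By (0.4)(c) and [Mu], the sixfold $\mathcal L\subset\mathbb P^{11}$ is either $\mathbb P^1\times\mathbb P^5$ or a linear section of $\mathbb S_{10}$. In the first case $X=G(2,8)$, by (0.3)(b).

In the second case, the quadrics through $\mathcal L$ are the restrictions of the quadrics through $\mathbb S_{10}$. The latter form a $\mathbb P^9$, in which those of rank eight form a smooth quadric $\Theta$. By (0.4)(b), $|V-2x|$ embeds in this $\mathbb P^9$, and $c\ge n+1-\delta=9$. So $\Theta\cap|V-2x|$ is an irreducible quadric, and $\det II$ vanishes on it.

The cubic $\Delta\cap|V-2x|$ is then the union of this quadric and a hyperplane. As $x$ varies, the hyperplanes sweep out a component of $\Delta$ of degree one. This contradicts (3.0). ∎

## 5. The classification

**(5.1) Examples.** All the varieties in the Theorem have codegree four. For those in item 1 the discriminant is the quartic invariant of the corresponding Freudenthal triple system, see [LaM]. For those in item 2 it is the symmetric $4\times4$ determinant, the $4\times4$ determinant, or the Pfaffian of order eight. The threefold in item 3 is treated below. The codegree of a scroll over a curve equals its degree, which covers item 4.

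**(5.2) Proof of the Theorem.** Let $\operatorname{codeg}(X,V)=4$. Suppose first that the defect is zero.

If $n=1$, then $2\deg X+2g-2=4$, so $X$ is the twisted cubic.

Let $n=2$. Apart from the plane and the Veronese surface, the codegree of a surface is at least its degree, with equality only for scrolls (Marchionna and Gallarati, see [LM, §5]). Surfaces of degree at most three do not have codegree four. So $X$ is $S(1,3)$ or $S(2,2)=\mathbb P^1\times Q^1$.

Let $n=3$. The bundle $K_X+2L$ is nef, because $X$ is not a linear space, a quadric or a scroll over a curve. By (1.2) it is trivial, so $X$ is a del Pezzo threefold. If $d$ is its degree and $\chi_{\rm top}$ its Euler characteristic, then
$$c_3(J_1(L))=24-2d-\chi_{\rm top}.$$
This is $24$, $16$, $10$ for $d=3,4,5$, and it is $6$ for the flag threefold. It is $4$ for $(\mathbb P^1)^3=\mathbb P^1\times Q^2$, for the threefold of degree seven, and for $v_2(\mathbb P^3)$.

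If $n\ge4$, we apply (2.1) and (4.2).

Now let the defect be $k>0$. A general linear section $X'$ of codimension $k$ has defect zero and codegree four. So it is one of the varieties just found.

The discriminant of $X'$ is a general projection of the discriminant of a section of codimension $k-1$. The latter is non-degenerate, of codimension two and degree four. Hence the curve $\Gamma$ attached to $X'$ has genus at most one.

But $g(\Gamma)=3$ for all the varieties of dimension at least three found above. When $-3K_{X'}=2(\dim X')L$, this follows from (1.2). For $\mathbb P^1\times Q^m$ with $m\ge3$, the discriminant is $(u,u)(v,v)-(u,v)^2=0$, with $u,v\in\mathbb C^{m+2}$. Its singular locus has codimension at least three in $|V|$, so it is normal.

Therefore $X'$ is a twisted cubic or a quartic scroll surface, and $X$ has sectional genus zero. Having positive defect, $X$ is a rational normal scroll of dimension at least three. Its degree equals its codegree, so it is $S(1,1,2)$ or $S(1,1,1,1)$. ∎

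## 6. Final remarks

**(6.1)** We have used throughout that $\phi_V$ is an embedding. If $L$ is only ample and spanned, every cover of $\mathbb P^1$ with four branch points has codegree four, just as covers with three branch points appear in [LM, (4.4)]. A classification in that setting would have to include such covers, and we have not addressed it.

**(6.2)** The methods of Section 1 apply to a discriminant hypersurface of any degree $d$. If it is normal and $X$ is prime, the argument of (3.0) shows that $n=(d-1)r$ and that $X$ is a Fano manifold of index $dr/2$ covered by quadrics $Q^r$. It would be interesting to classify these manifolds for $d\ge5$.

## References

[AC] C. Araujo, A.-M. Castravet, *Polarized minimal families of rational curves and higher Fano manifolds*, Amer. J. Math. 134 (2012).

[BS] M. C. Beltrametti, A. J. Sommese, *The Adjunction Theory of Complex Projective Varieties*, de Gruyter, 1995.

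[CS] P.-E. Chaput, P. Sabatino, *On homaloidal polynomial functions of degree 3 and prehomogeneous vector spaces*, arXiv:1011.5975.

[Ei] L. Ein, *Varieties with small dual varieties, I*, Invent. Math. 86 (1986).

[El] G. Elencwajg, *Les fibrés uniformes de rang 3 sur $\mathbb P_2(\mathbb C)$ sont homogènes*, Math. Ann. 231 (1978).

[EKP] P. Etingof, D. Kazhdan, A. Polishchuk, *When is the Fourier transform of an elementary function elementary?*, Selecta Math. 8 (2002).

[Fe] T. Fedorov, *On smooth projective varieties with positive duality defect*, arXiv:2611.34498.

[FL] B. Fu, J. Liu, *Normalized tangent bundle, varieties with small codegree and pseudoeffective threshold*, arXiv:2206.03770.

[HK] J.-M. Hwang, S. Kebekus, *Geometry of chains of minimal rational curves*, arXiv:math/0403352.

[IR1] P. Ionescu, F. Russo, *Conic-connected manifolds*, arXiv:math/0701885.

[IR2] P. Ionescu, F. Russo, *Varieties with quadratic entry locus, II*, Compos. Math. 144 (2008).

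[K] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[LaM] J. M. Landsberg, L. Manivel, *Representation theory and projective geometry*, arXiv:math/0203260.

[LM] A. Lanteri, R. Muñoz, *Discriminant loci of ample and spanned line bundles*, arXiv:math/0701870.

[LT] A. Lanteri, C. Turrini, *Projective threefolds of small class*, Abh. Math. Sem. Univ. Hamburg 57 (1987).

[Mo] N. Mok, *Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents*, AMS/IP Stud. Adv. Math. 42 (2008).

[Mu] S. Mukai, *Biregular classification of Fano 3-folds and Fano manifolds of coindex 3*, Proc. Nat. Acad. Sci. USA 86 (1989).

[O] G. Occhetta, *A characterization of products of projective spaces*, Canad. Math. Bull. 49 (2006).

[R] F. Russo, *Varieties with quadratic entry locus, I*, arXiv:math/0701889.

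[T] E. Tevelev, *Projective Duality and Homogeneous Spaces*, Springer, 2005.

[Y] Ye, *Legendrian varieties of codegree four, the curvature quartic and Freudenthal triple systems*, arXiv:2612.13558.

[Z] F. L. Zak, *Tangents and Secants of Algebraic Varieties*, Transl. Math. Monogr. 127, AMS, 1993.
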